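\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}\newcommand{\de}{\delta}\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}
\newcommand{\ze}{\zeta}\newcommand{\na}{\nabla}\newcommand{\pa}{\partial}
\newcommand{\vt}{\vartheta}\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
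\newcommand{\cN}{\mathcal N}\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}\newcommand{\ccP}{\mathscr P}
\newcommand{\bE}{\mathbf E}\newcommand{\bX}{\mathbf X}
\newcommand{\dive}{\operatorname{div}}\newcommand{\curl}{\operatorname{curl}}
\newcommand{\nm}[1]{\Vert#1\Vert}

\title[Free-boundary Euler in a container]{Well-posedness and finite-time singularities for the rotational free-boundary Euler equations with surface tension in a container}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional incompressible Euler equations with surface tension for a liquid whose free surface meets the wall of a container at a prescribed angle. For every acute angle, we prove local existence, uniqueness, and stability for rotational data, with vorticity that need not vanish on the contact line. We then show that solutions can break down in finite time. For axisymmetric flows in a cylindrical glass, the vorticity on the contact line obeys an exact Riccati equation. This gives an explicit bound on the lifespan under an open condition on the data, which is met by smooth data arbitrarily close to rest or to a slow rigid rotation.
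\end{abstract}

\maketitle

\section{Introduction}
In this paper we study a rotational liquid with surface tension that is partly bounded by a rigid wall, such as water stirred in a glass. When the contact angle is acute, we show that the Euler equations determine the motion for a short time, and that the motion can become singular however gentle and smooth the stirring is.

Let the container $\cC\subset\RR^3$ be an open set with smooth boundary. The liquid fills a bounded connected open set $\Om(t)\subset\cC$. Its free surface $\Ga(t)=\overline{\pa\Om(t)\cap\cC}$ is an embedded surface whose boundary is the contact line $\ga(t)=\Ga(t)\cap\pa\cC\neq\emptyset$. The equations are
\begin{subequations}\label{euler}
\begin{alignat}{2}
\pa_tu+u\cdot\na u+\na p=-ge_3,\qquad \dive u&=0&\quad&\text{in }\Om(t),\label{eu1}\\
u\cdot n&=0&&\text{on }\pa\Om(t)\setminus\Ga(t),\\
\text{normal speed of }\Ga(t)&=u\cdot n&&\text{on }\Ga(t),\label{eu3}\\
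p&=\si\kappa&&\text{on }\Ga(t),\label{eu4}\\
\text{contact angle}&=\theta&&\text{on }\ga(t).\label{eu5}
\end{alignat}
\end{subequations}
Here $u$ is the velocity, $p$ the pressure, $n$ the outer normal, and $\kappa$ the sum of the principal curvatures. The gravity $g$, the surface tension $\si>0$, and the angle $\theta$, measured inside the liquid, are constants. Condition \eqref{eu5} is Young's law.

When the free surface stays away from the wall, rotational solutions with surface tension were constructed by Schweizer \cite{Sc}, Coutand and Shkoller \cite{CS1}, and Shatah and Zeng \cite{SZ1,SZ2}. Disconzi and Kukavica \cite{DK} obtained a priori estimates with velocity in $H^3$ from time-differentiated energy estimates, the ellipticity of the curvature, and the Cauchy invariance. With Tuffaha \cite{DKT} they lowered the exponent to $2.5+\de$.

A contact line creates an edge, at which elliptic regularity is limited. For $\si=0$, Alazard, Burq, and Zuily \cite{ABZ} treated right angles, and de Poyferr\'e \cite{Po} proved a priori estimates for small angles. For $\si>0$, Ming and Wang \cite{MW1,MW2} proved well-posedness for plane irrotational flows with acute angles, using a frictional variant of \eqref{eu5}. Huang, Li, and Wang \cite{HLW} treated plane compressible flows, and note that their method also covers plane incompressible flows with vorticity. We know of no existence theorem with a contact line for rotational flows in three dimensions, where vortex stretching is present.

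Known singularities of free-boundary flows include self-intersection of the surface \cite{CCFGG,CS2}, collapse of a cavity \cite{LY}, and singularities of waves with angled crests \cite{CEG}; see also the growth result \cite{HLY} and the blow-up criterion \cite{HaLY}. For singularities in fixed domains we refer to \cite{LH,El,CH,OA}. The works closest to ours are those of Elgindi and Jeong \cite{EJ1,EJ2}, who found that at a corner of a fixed domain the dynamics closes locally and can blow up. We use this idea. The new observation is that a capillary liquid supplies the corner by itself, in a smooth container, and that Young's law closes the equations there although the surface is free.

Our aim is thus twofold. Theorem~\ref{T1} gives local well-posedness of \eqref{euler} with vorticity for all $\theta\in(0,\pi/2)$, without symmetry or smallness. Theorem~\ref{T2} and Corollary~\ref{C1} give the breakdown. The existence proof follows the general plan of \cite{Sc,DK}. We organize the energy estimate around the Hessian of the Hamiltonian \cite{Za,LMMR}, as Rousset and Tzvetkov \cite{RT} did for irrotational waves without a contact line. The main difficulty is that $H^3$ regularity of the velocity is not available at an edge with $\theta\ge\pi/3$. We therefore propagate the vorticity in a space that tolerates the edge singularity and still controls two time derivatives.

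The results are stated in Section~\ref{S2}. Sections~\ref{S3} and~\ref{S4} contain auxiliary results and div-curl estimates, and Section~\ref{S5} the Hamiltonian form of the system. Spatial regularity is recovered in Section~\ref{S6}, and the data are discussed in Section~\ref{S7}. Sections~\ref{S8} and~\ref{S9} give the energy estimates. The theorems are proved in Sections~\ref{S10} and~\ref{S11}.

\section{The system in a fixed domain and the main results}\label{S2}
Throughout, $0<\theta<\pi/2$. Choose a smooth vector field that is tangent to $\pa\cC$ and crosses $\Ga(0)$ transversally in the outward direction. Choose also a smooth surface $\Si$, close to $\Ga(0)$ in $C^1$, with boundary $\ga\subset\pa\cC$. Together with a part $S$ of the wall, $\Si$ bounds a reference domain $\Om$ with outer normal $N$. The flow lines of the vector field give coordinates $(y,s)\in\Si\times(-s_0,s_0)$. We parametrize them so that $dx=dy\,ds$, where $dy$ is the area element of $\Si$. Then $e=\pa_s$ satisfies $e\cdot N=1$ on $\Si$ and $e\cdot N=0$ on $S$. We write $\Ga(t)$ as a graph $s=\eta(t,y)$.

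Functions on $\Si$ are extended to $\Om$ by
\begin{equation}\label{Lambda}
\La\ze(y,s)=\psi_0(s)\sum_j\psi_j'(y)\int_{\RR^2}k(z)\,(\psi_j\ze)(y+|s|z)\,dz .
\end{equation}
Here $\{\psi_j\}$ is a partition of unity subordinate to charts with values in $\{y_1\ge0\}$, and $\psi'_j$, $\psi_0$ are cutoffs equal to one on $\operatorname{supp}\psi_j$ and near $s=0$, respectively. The kernel $k\in C_c^\infty(\{z_1>0\})$ has integral one. If $\Si$ is close to $\Ga(0)$ and $\operatorname{supp}k$ is close to the origin, then $\Theta(y,s)=(y,s+\La\eta)$, extended by the identity, is a diffeomorphism of $\Om$ onto $\Om(t)$ for $\eta$ near $\eta(0)$ in $C^1$. Set
\begin{gather*}
F=\na\Theta,\qquad J=\det F=1+\pa_s\La\eta,\qquad A=JF^{-1}F^{-T},\\
\al=F^T(u\circ\Theta),\qquad U=A\al,\qquad \om=\curl\al,\qquad b=J^{-1}\big(U-(\La\eta_t)e\big),\\
\pi=(p+gx_3)\circ\Theta+q,\qquad q=J^{-1}\big(\tfrac12U\cdot\al-(\La\eta_t)\,\al\cdot e\big).
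\end{gather*}
Thus $\al$ is the pull-back of the velocity as a one-form, and $b$ is the velocity relative to the coordinates. Equations \eqref{eu1}--\eqref{eu3} become
\begin{align}
\al_t+\om\times b+\na\pi&=0,\label{mom}\\
\int_\Om U\cdot\na\chi&=\int_\Si\eta_t\chi,\qquad\chi\in H^1(\Om).\label{kin}
\end{align}
In particular, $b$ is tangent to $\Si$ and to $S$, and hence to $\ga$.

\begin{notation}
The norms of $H^m(\Om)$ and $H^m(\Si)$ are $\nm\cdot_m$ and $\nm\cdot_{m,\Si}$. Let $\rho(x)=\operatorname{dist}(x,\ga)$ and $Q_x=\Om\cap B(x,\rho(x)/2)$. Fix $0<\de<\min(1/2,\pi/\theta-2)$ and a smooth vector field $\tau$ that is tangent to $\Si$ and $S$ and does not vanish on $\ga$. We define $V^2$ and $V^3$ by
\begin{gather*}
[f]=\nm f_{L^\infty}+\sup_{x\in\Om}\sum_{j=1}^2\rho(x)^{j-3/2-\de}\nm{\na^jf}_{L^2(Q_x)},\\
\nm f_{V^2}=[f]+\nm{\tau\cdot\na f}_1,\qquad \nm f_{V^3}=\nm f_{V^2}+\nm{\na f}_{V^2}.
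\end{gather*}
Away from $\ga$ these spaces are $H^2$ and $H^3$. We show below that $H^3\subset V^3\subset H^2\cap C^{1,\de}(\overline\Om)$. The states $Z=(\eta,\al)$ are measured in
\[
\bE=H^1(\Si)\times L^2(\Om),\qquad \bX=W^{7/4,4}(\Si)\times L^8(\Om).
\]
Note that $W^{7/4,4}(\Si)\subset C^{1,1/4}(\Si)$. We denote by $\cU$ a sufficiently small ball in $\bX$ centered at the initial state $Z_0=(\eta_0,\al_0)$.
\end{notation}

\begin{definition}\label{D1}
A solution of \eqref{euler} is \emph{regular} if, locally in time and in coordinates as above,
\begin{equation}\label{class}
\nm\eta_{3.5,\Si}+\nm{\eta_t}_{2.5,\Si}+\nm{\eta_{tt}}_{1,\Si}+\nm\al_{V^3}+\nm{\al_t}_{1.5}+\nm{\al_{tt}}_0
\end{equation}
is bounded. Consider data $Z_0\in H^{3.5}(\Si)\times V^3$ that satisfy \eqref{eu5} and whose velocity is divergence-free and tangent to the wall. They are \emph{admissible} if
\begin{itemize}
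\item[(a)] $\eta_1=U_0\cdot N$ belongs to $H^{2.5}(\Si)$, and the graph of $\eta_0+t\eta_1$ has contact angle $\theta+o(t)$;
\item[(b)] the initial value $\eta_2$ of $\eta_{tt}$, computed from the equations, belongs to $H^1(\Si)$.
\end{itemize}
\end{definition}
In detail, (b) asks for $\al_1\in L^2$, $\pi_0\in H^1$, and $\eta_2\in H^1(\Si)$ such that \eqref{mom}, \eqref{eu4}, and the time derivative of \eqref{kin} hold at $t=0$ with $(\al_t,\pi,\eta_t,\eta_{tt})=(\al_1,\pi_0,\eta_1,\eta_2)$. Admissibility is necessary for the existence of a regular solution. By Proposition~\ref{dense}, any smooth data with contact angle $\theta$ can be approximated by admissible ones.

\begin{theorem}\label{T1}
Let $\si>0$ and $0<\theta<\pi/2$. For all admissible data there exist $T>0$ and a regular solution of \eqref{euler} on $[0,T]$. Two regular solutions with the same data coincide. Moreover, regular solutions $Z,Z'\colon[0,T]\to\cU$ satisfy
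\begin{equation}\label{stab}
\sup_{[0,T]}\nm{Z-Z'}_{\bE}\le C\nm{Z(0)-Z'(0)}_{\bE},
\end{equation}
where $C$ depends on $T$ and on their norms \eqref{class}.
\end{theorem}

We next describe the singularities, using cylindrical coordinates $(r,\vt,x_3)$. Let $g\ge0$, and let $\cC$ be a \emph{glass}: a smooth axisymmetric container that coincides with $\{r<R\}$ in $\{x_3>-d\}$, where $d>0$, and for which $\cC_-=\cC\cap\{x_3<0\}$ is bounded. We assume that the liquid has the volume of $\cC_-$ and wets the part of the wall below a circle $\ga(0)$ at height $z_0>-d$. We also assume that it has too little energy to uncover the whole vertical wall:
\begin{equation}\label{deep}
\frac12\int_{\Om(0)}|u_0|^2+\si|\Ga(0)|-2\pi R\si z_0\cos\theta+g\Big(\int_{\Om(0)}x_3-\int_{\cC_-}x_3\Big)<2\pi R\si d\cos\theta .
\end{equation}
For axisymmetric data define the two numbers
\[
\la_0=-\frac{\tan\theta}2\,(\curl u_0)_\vt\Big|_{\ga(0)},\qquad
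\mu=-\frac{\tan\theta}R\,\pa_3\big(u_{0\vt}^2\big)\Big|_{\ga(0)} .
\]
Thus $\mu>0$ means that the liquid on the wall swirls faster just below the contact line than on it.

\begin{theorem}\label{T2}
Consider admissible axisymmetric data in a glass that satisfy \eqref{deep}.

\noindent{\rm(i)} If $\mu>0$ and $\la_0>-\sqrt\mu$, then there is no regular solution on $[0,T_*]$, where
\[
T_*=\int_{\la_0}^\infty\frac{2\,d\la}{\la^2-\la_0^2+\mu}<\infty .
\]
If the solution is regular on $[0,T_*)$, then $(T_*-t)^2|\curl u|$, evaluated on $\ga(t)$, has a positive limit as $t\to T_*$.

\noindent{\rm(ii)} Suppose that $\mu<0$, or that $\mu>0$ and $\la_0<-\sqrt\mu$. If $\curl u_0$ is not tangent to $\Ga(0)$ on $\ga(0)$, then the solution either breaks down in finite time or has exponentially growing vorticity.
\end{theorem}

\begin{corollary}\label{C1}
Let $d$ be large in terms of $R,\si,g,\theta$. There is $c>0$ with the following property. For $0<\varpi\le c$ and $0<\ep\le c\varpi^2$, there are $C^\infty$ admissible data whose solution breaks down no later than $\pi/\sqrt\ep$, and which differ by $O(\ep/\varpi)$, in every $C^m$ norm, from the steady rigid rotation with angular velocity $\varpi$. In particular, there are smooth perturbations of the rest state of size $O(\varpi)$ with lifespan $O(1/\varpi)$.
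\end{corollary}

Two limitations should be noted. We do not exclude that regularity is lost before $T_*$ by another mechanism. We also prove nothing for $\theta\ge\pi/2$. For $\theta>\pi/2$ the edge singularity $\rho^{\pi/\theta-1}$ of the velocity is not Lipschitz, so a different class of solutions would be needed.

\section{Auxiliary results}\label{S3}
\begin{lemma}\label{ext}
Let $1<p<\infty$.

\noindent{\rm(i)} We have $\La\ze|_\Si=\ze$. The operator $\La$ maps $C^1(\Si)$ to $C^1(\overline\Om)$, $W^{m-1/p,p}(\Si)$ to $W^{m,p}(\Om)$ for integers $m\ge1$, and $H^m(\Si)$ to $H^{m+1/2}(\Om)$ for real $m\ge1/2$.

\noindent{\rm(ii)} The adjoint $\La^*$ maps $L^p(\Om)$ to $W^{1-1/p,p}(\Si)$ and $H^1(\Om)$ to $H^{1.5}(\Si)$. There is a bounded linear map $G\mapsto f$ from $L^4(\Om)$ to $W^{3/4,4}(\Si)$ such that $\int_\Om G\cdot(\La\ze,\na\La\ze)=\int_\Si f\cdot(\ze,\na\ze)$.

\noindent{\rm(iii)} If $c$ is Lipschitz and tangent to $\Si$, then $\nm{\La(c\cdot\na\ze)-c\cdot\na\La\ze}_1\le C\nm c_{W^{1,\infty}}\nm\ze_{1,\Si}$.
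\end{lemma}
\begin{proof}
It suffices to consider $\mathcal Tf=\int k(z)f(y+|s|z)\,dz$ on $\{y_1>0,\ -1<s<0\}$. This is the usual right inverse of the trace, which gives (i). Its adjoint is
\[
\mathcal T^*G(y)=\iint k(z)\,G(y-|s|z,s)\,1_{\{y_1>|s|z_1\}}\,dz\,ds .
\]
The $j$th Littlewood--Paley piece of this function has $L^p$ norm at most $C\int(1+2^j|s|)^{-2}\nm{G(\cdot,s)}_{L^p}ds$. Hardy's inequality then gives the first claim in (ii). For $G\in H^1$, localized by the cutoffs, we have $\pa_2\mathcal T^*G=\mathcal T^*\pa_2G$ and
\[
\pa_1\mathcal T^*G=\mathcal T^*\pa_1G+\int k(z)z_1^{-1}\,G\big(0,\,y_2-y_1z_2/z_1,\,-y_1/z_1\big)\,dz .
\]
The last term is in $H^{1/2}(\{y_1>0\})$ by the trace theorem, since $z_1$ is bounded below on $\operatorname{supp}k$. This proves the second claim. The third follows from the first, because each first derivative of $\mathcal Tf$ is a sum of operators of the same type applied to $\pa_if$.

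For (iii), note that $c_i(y',0)-c_i(y,s)$ and the component $c_s(y,s)$ are $O(|s|)$ when $|y-y'|\le C|s|$. Hence $\mathcal T(c\cdot\na f)-c\cdot\na\mathcal Tf$ is an integral operator acting on $\na f$ whose kernel is supported in that set and is $O(|s|^{-2})$, together with its gradient. Apply Schur's test for each $s$.
\end{proof}

\begin{lemma}\label{Vlem}
We have $H^2\subset V^2\subset H^1\cap C^\de(\overline\Om)$, and $V^2$, $V^3$ are algebras. Moreover,
\begin{alignat}{2}
\nm{ff'}_1&\le C[f]\,\nm{f'}_1,\label{mult}\\
\nm{c\cdot\na f}_1&\le C\nm c_2\,[f]&\quad&\text{if $c=0$ on $\ga$},\label{con0}\\
\nm{c\cdot\na f}_1&\le C\nm c_2\nm f_{V^2}&&\text{if $c$ is tangent to $\ga$}.\label{con}
\end{alignat}
\end{lemma}
\begin{proof}
Cover $\Om$, with bounded overlap, by coordinate balls and half-balls $Q$ whose diameter is a small multiple of $\rho$. Using these in place of $Q_x$ gives an equivalent norm. The scaled Sobolev inequalities give
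\[
\nm{\na f}_{L^p(Q)}\le C\rho^{\de-1+3/p}[f],\qquad 2\le p\le6 .
\]
Morrey's inequality along chains of such sets yields $V^2\subset C^\de$. The inclusion $H^2\subset V^2$ follows from $H^1\subset L^6$ and $\de<1/2$.

We use two Hardy inequalities in the variable $\rho$. The first is $\nm{\rho^{\de-1}f'}_0\le C\nm{f'}_1$. The second is $\nm{\rho^{\de-2}c}_0\le C\nm{\rho^{\de-1}\na c}_0+C\nm c_0$, for $c\in H^2$ vanishing on $\ga$. They give
\begin{align*}
\nm{f'\na f}_0^2&\le\sum_Q\nm{\na f}^2_{L^3(Q)}\nm{f'}^2_{L^6(Q)}\le C[f]^2\sum_{j\le1}\nm{\rho^{\de+j-1}\na^jf'}_0^2\le C[f]^2\nm{f'}_1^2,\\
\nm{c\,\na^2f}_0^2&\le C[f]^2\sum_Q\rho^{2\de-1}\nm c^2_{L^\infty(Q)}\le C[f]^2\sum_{j\le2}\nm{\rho^{\de+j-2}\na^jc}_0^2\le C[f]^2\nm c_2^2 .
\end{align*}
This proves \eqref{mult} and \eqref{con0}. For \eqref{con}, write $c=c_\parallel\tau+c_\perp$ with $c_\parallel,c_\perp\in H^2$ and $c_\perp=0$ on $\ga$. The algebra property follows from \eqref{mult} and the $L^4(Q)$ bound on gradients.
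\end{proof}

\begin{remark}\label{chart}
The notion of a regular solution does not depend on the coordinates. The bounds on $\eta$ are preserved by the chain rule. Two choices of $\Theta$ differ by a diffeomorphism $\Psi$ that respects the faces, with $\Psi\in H^4$, $\Psi_t\in H^3$, and $\Psi_{tt}\in H^{1.5}$. The field $\Psi_t\circ\Psi^{-1}$ and the push-forward of $\tau$ are tangent to the edge, so the bounds on $\al$ are preserved by \eqref{con}.
\end{remark}

\begin{lemma}\label{transport}
Let $b$ be tangent to $\Si$ and $S$, with $T\sup_{[0,T]}\nm b_{V^3}\le1$. Let $\om_0\in V^2$ be divergence-free. Then $\om_t+\curl(\om\times b)=0$ has a solution with data $\om_0$, unique in $L^\infty L^2$, and
\[
\nm\om_{V^2}\le C\nm{\om_0}_{V^2},\qquad\nm{\om_t}_1\le C\nm b_{V^3}\nm{\om_0}_{V^2},
\]
where $C$ does not depend on $b$.
\end{lemma}
\begin{proof}
For divergence-free fields the equation reads $\om_t+b\cdot\na\om=M\om$, where $M=\na b-(\dive b)I\in V^2$. In this form it preserves $\dive\om=0$ and is solved by characteristics. The flow $\Psi_t$ of $b$ is uniformly bi-Lipschitz and preserves $\ga$, so it changes $\rho$ by a bounded factor. Clearly $\nm\om_{L^\infty}\le C\nm{\om_0}_{L^\infty}$.

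Away from $\ga$ we have $b\in H^3$, and so $\om\in H^2$. For $Q$ as above set $m(t)=\sum_{j=1}^2\rho^{j-3/2-\de}\nm{\na^j\om}_{L^2(\Psi_tQ)}$. Differentiating the equation and using the scaled Sobolev inequality on $\Psi_tQ$, we get $m'\le C\nm b_{V^3}(m+\nm\om_{L^\infty})$. Hence $[\om]\le C[\om_0]$.

The commutator $b\cdot\na\tau-\tau\cdot\na b$ belongs to $H^2$ and is tangent to $\ga$. Write it as $c_\parallel\tau+c_\perp$. Then $f=\tau\cdot\na\om$ solves
\[
f_t+b\cdot\na f=(M+c_\parallel)f+(\tau\cdot\na M)\om+c_\perp\cdot\na\om .
\]
By \eqref{mult} and \eqref{con0}, the coefficient is a multiplier of $H^1$, and the last two terms are bounded in $H^1$ by $C\nm b_{V^3}[\om]$. This bounds $\nm f_1$. The estimate for $\om_t$ follows from \eqref{con}.
\end{proof}

The energy is $H=K+P$, where
\[
K(\eta,\al)=\frac12\int_\Om A\al\cdot\al,\qquad P(\eta)=\si|\Theta(\Si)|-\si\cos\theta\,|\Theta(S)|+g\int_{\Theta(\Om)}x_3 .
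\]
The wetted area is an integral over $\ga$, which we write as the integral of a divergence. Then $P=\int_\Si L(y,\eta,\na\eta)$, where $L$ is smooth and has a positive definite Hessian in $\na\eta$. The first variation is \cite[Chapter~1]{Fi}
\begin{equation}\label{varP}
P'(\eta)[\ze]=\int_\Si(\si\kappa+gx_3)\circ\Theta\ \ze+\si\int_\ga(\cos\theta_\eta-\cos\theta)\,m_\eta\,\ze,
\end{equation}
where $\theta_\eta$ is the contact angle of the graph and $m_\eta>0$.

\begin{lemma}\label{varlem}
Let $Z\in\cU$ with $\al\in H^1$, let $\ze$ be smooth, and put $\xi=J^{-1}(\La\ze)e$. Then
\begin{equation}\label{varK0}
\pa_\eta K[\ze]=\frac12\int_\Si J^{-1}(U\cdot\al)\ze-\int_\Om U\cdot\big(\na(\al\cdot\xi)+\om\times\xi\big).
\end{equation}
If \eqref{kin} holds, this becomes
\begin{equation}\label{varK}
\pa_\eta K[\ze]=\int_\Si\Big(q+\La^*\big(e\cdot(\om\times b)\big)\Big)\ze .
\end{equation}
\end{lemma}
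\begin{proof}
By density we may assume in \eqref{varK0} that $\eta$ and $\al$ are smooth. The variation of $\Theta$ is $F\xi$, so the metric $F^TF$ varies by its Lie derivative along $\xi$. If $\al$ also varied by $\cL_\xi\al=\na(\al\cdot\xi)+\om\times\xi$, the variation of the integrand would be $\frac12\dive((U\cdot\al)\xi)$. Subtracting the contribution of $\cL_\xi\al$ gives \eqref{varK0}. For \eqref{varK}, take $\chi=\al\cdot\xi$ in \eqref{kin} and use $-U\cdot(\om\times e)=Je\cdot(\om\times b)$.
\end{proof}

Consequently, for a regular solution the two conditions \eqref{eu4} and \eqref{eu5} are together equivalent to
\begin{equation}\label{dyn}
\pa_\eta H[\ze]=\int_\Si\pi\ze+\int_\Om(\La\ze)\,e\cdot(\om\times b),\qquad\ze\in H^1(\Si).
\end{equation}

Let $Y_1$ be the space of functionals $\ze\mapsto\int_\Si(f\cdot\na\ze+f_0\ze)$ with $f\in W^{3/4,4}$ and $f_0\in L^3$, equipped with the quotient norm.

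\begin{lemma}\label{surf}
{\rm(i)} If $a\in W^{3/4,4}(\Si)$ is symmetric and positive definite, the form $\int_\Si(a\na\ze\cdot\na\ze'+\ze\ze')$ defines an isomorphism of $W^{7/4,4}(\Si)$ onto $Y_1$.

\noindent{\rm(ii)} Let $\eta\in W^{7/4,4}$ satisfy $P'(\eta)[\ze]=\int_\Si f\ze$ for all $\ze\in H^1(\Si)$. If $f\in H^m$ with $m\in\{1/8,1,3/2\}$, then $\eta\in H^{m+2}$.

\noindent{\rm(iii)} If $\eta\in H^{3.5}$, $\eta_1\in H^1$, and $P''(\eta)[\eta_1,\ze]=\int_\Si f\ze$ for all $\ze\in H^1(\Si)$, with $f\in H^{0.5}$, then $\eta_1\in H^{2.5}$.

\noindent The corresponding bounds hold in each case.
\end{lemma}
\begin{proof}
These are consequences of the classical theory of the conormal problem on a smooth surface with boundary; see \cite{Tr,Ta}. For smooth coefficients, the map from data in divergence form to the gradient of the solution is bounded on $W^{m,p}$ for $m\ge0$. By freezing coefficients, this remains true on $L^4$ for continuous $a$, on $W^{3/4,4}$ for $a$ in that algebra, on $H^{1/8}$ for $a\in C^{1/4}$, on $H^1$ for $a\in W^{1,4}$, and on $H^{1.5}$ for $a\in H^2$. This gives (iii), and also (i) because $W^{2,3}\subset W^{7/4,4}$. For (ii), apply the same results to tangential difference quotients of $\eta$, and recover the second normal derivative from the equation. Starting from $\eta\in C^{1,1/4}$, one obtains in turn $H^{17/8}$, $W^{2,4}$, $H^3$, and $H^{3.5}$, as far as the regularity of $f$ permits.
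\end{proof}

\section{Div-curl estimates}\label{S4}
We quote two results. Let $W$ be a wedge of opening less than $\pi/2$ whose edge passes through the origin, and put $W_r=W\cap B(0,r)$. Consider the Neumann problem
\[
\int_{W_2}\na\phi\cdot\na\chi=\ell(\chi),\qquad\chi\in H^1(W_2),
\]
where $\ell(1)=0$. Since $W_2$ is convex, the theorem of Geng and Shen \cite{GS} gives
\begin{equation}\label{GS}
\nm{\na\phi}_{L^p(W_2)}\le C\nm\ell_{(W^{1,p'})^*},\qquad2\le p<\infty .
\end{equation}
If $\ell(\chi)=\int(f\cdot\na\chi-f_0\chi)$, then \cite[\S23]{Da}
\begin{equation}\label{Da}
\nm{\na\phi}_{H^m(W_1)}\le C\nm f_{H^m(W_2)}+C\nm{f_0}_{H^{m-1}(W_2)},\qquad1\le m\le2 .
\end{equation}
The case $m=1$ is the $H^2$ estimate in convex domains. The case $m=2$ reduces, by differentiation along the edge, to $H^3$ regularity in acute plane sectors \cite[Chapter~5]{Gr}. In a half-space, \eqref{Da} holds for all $m\ge1$.

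We also use the regularized Poincar\'e operator $\cR$ of a bounded convex domain \cite{CM}. It maps $H^{m-1}$ to $H^m$ and $C^\de$ to $C^{1,\de}$, and $\curl\cR\om=\om$ when $\dive\om=0$.

We take $\cU$ so small that all contact angles of its elements lie in a compact subinterval of $(0,\pi/(2+\de))$.

\begin{proposition}\label{divcurl}
Let $A$ correspond to an element of $\cU$.

\noindent{\rm(i)} The form $\int_\Om(A\na\phi\cdot\na\chi+\phi\chi)$ defines an isomorphism of $W^{1,8}(\Om)$ onto $W^{1,8/7}(\Om)^*$.

\noindent{\rm(ii)} Let $\al\in L^2$ satisfy
\begin{equation}\label{dc}
\curl\al=\om,\qquad\dive(A\al-f)=f_0,\qquad(A\al-f)\cdot N=0\ \text{ on }\pa\Om .
\end{equation}
Then $\nm\al_m\le C(\nm\om_{m-1}+\nm f_m+\nm{f_0}_{m-1}+\nm\al_0)$ for $m=1$. If $A\in H^l$ with $3/2<l\le2$, the same holds for $1\le m\le l$.

\noindent{\rm(iii)} If $A\in H^3$, then $\nm\al_{V^3}\le C(\nm\om_{V^2}+\nm f_3+\nm{f_0}_2+\nm\al_0)$.

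\noindent The constants depend on the indicated norms of $A$.
\end{proposition}
\begin{proof}
Near a point of $\ga$, a smooth change of variables followed by a linear one maps $\Om$ to a wedge $W$ and makes $A(0)=I$. The opening of $W$ is the contact angle at that point. Near other points we obtain a half-space or the whole space. Writing $\al=\cR\om+\na\phi$ locally reduces (ii) to a Neumann problem.

After dilation and multiplication by a cutoff, $A-I$ is small in $W^{1,4}$, and also in $H^l$ if $A\in H^l$. It is therefore a small multiplier of $L^p$ and of the relevant space $H^m$. We localize $\phi$ and move $(A-I)\na\phi$ to the right-hand side. By \eqref{GS} and \eqref{Da}, the resulting Neumann series converges both in $L^2$ and in the better space, which proves regularity together with the estimate. The same argument shows that the constants are locally uniform in the opening. The localization errors are of lower order if we treat $p=6$ before $p=8$, and $m=1$ before $m>1$. This proves (i) and (ii), as well as the local $H^3$ estimate away from $\ga$ when $A\in H^3$.

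We turn to (iii), assuming that the norms on its right-hand side are at most one. By (ii), $\al$ is bounded in $H^2\subset C^{1/2}$. Pull \eqref{dc} back by the flow of $\tau$ and apply (ii), with $m=2$, to the difference quotients. This bounds $\tau\cdot\na\al$ in $H^2$. It remains to bound $[\na\al]$ near $\ga$.

In the coordinates above, $A\al-f=\na\phi-G$ with $G=f-(A-I)\al-\cR\om$. Since $A,f\in C^{1,1/2}$, $\al\in C^{1/2}$, and $\cR\om\in C^{1,\de}$, there is an affine field $G_1$ such that $G=G_1+O(|x|^{1+\de})$. Also, $f_0=f_0(0)+O(|x|^\de)$.

Let the edge be the $x_3$-axis and let $\theta_*$ be the opening. By separation of variables, the homogeneous harmonic functions in $W$ with locally finite energy and zero Neumann data have degrees $i+j\pi/\theta_*$, with integers $i,j\ge0$. Put $\nu=\min(3,\pi/\theta_*)>2+\de$. Those of degree less than $\nu$ span
\[
\mathcal H=\operatorname{span}\{1,\ x_3,\ 2x_3^2-x_1^2-x_2^2\}.
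\]
Consider the map that sends a polynomial of degree at most two to its Laplacian and its normal derivatives on the two faces. It acts between spaces of dimensions $10$ and $7$ and has kernel $\mathcal H$, so it is onto. Hence there is such a polynomial $\phi_*$ with
\begin{equation}\label{poly}
\dive(\na\phi_*-G_1)=f_0(0),\qquad(\na\phi_*-G_1)\cdot N=0 .
\end{equation}
Let $I(r)=\inf_{\psi\in\mathcal H}\nm{\na(\phi-\phi_*-\psi)}_{L^2(W_r)}$. Compare $\phi-\phi_*$ with the harmonic function that has the same values on $W\cap\pa B(0,r)$ and zero Neumann data on the faces. Expanding the latter in homogeneous harmonics gives
\[
I(\ep r)\le C\ep^{\nu+1/2}I(r)+Cr^{5/2+\de},\qquad0<\ep<1 .
\]
Iteration with a small fixed $\ep$ yields $I(r)\le Cr^{5/2+\de}$, and the minimizers converge, modulo constants, as $r\to0$. We add their limit to $\phi_*$, which preserves \eqref{poly}. Let $\al_*$ be the sum of $\na\phi_*$ and the first-order Taylor polynomial of $\cR\om$. It is affine, with bounded coefficients, and
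\begin{equation}\label{camp}
\nm{\al-\al_*}_{L^2(W_r)}\le Cr^{5/2+\de}.
\end{equation}
In particular $\al_*(0)=\al(0)$, so the first-order Taylor polynomial of $f-A\al_*$ is $G_1-\na\phi_*$. By \eqref{poly}, the field $\al-\al_*$ solves \eqref{dc} locally with data
\[
\om-\om(0),\qquad f-A\al_*-(G_1-\na\phi_*),\qquad f_0-f_0(0).
\]
Let $Q$ be one of the sets in the proof of Lemma~\ref{Vlem}, at distance $\rho$ from $\ga$, and take the origin at a nearest point of $\ga$. After rescaling a neighborhood of $Q$ to unit size, these three functions are $O(\rho^\de)$ in $H^2$, $O(\rho^{3/2})$ in $H^3$, and $O(\rho^{1/2})$ in $H^2$, respectively. The local $H^3$ estimate and \eqref{camp} give
\[
\sum_{j\le3}\rho^{j-3/2}\nm{\na^j(\al-\al_*)}_{L^2(Q)}\le C\rho^{1+\de},
\]
and hence $[\na\al]\le C$.
\end{proof}

\section{The Hamiltonian form of the system}\label{S5}
\begin{notation}
We set
\[
E=H^1(\Si)\times H^1(\Om),\qquad X=W^{7/4,4}(\Si)\times W^{1,8}(\Om),\qquad Y=Y_1\times W^{1,8/7}(\Om)^*\subset E^*,
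\]
and write $\nm\cdot_*$ for the norm of $E^*$. For $w=(\ze,\chi)$ let $\iota w=(\ze,\na\chi)$. A vector field $a$ is identified with the pair $(0,a)$. We define
\[
\langle\cS w,w'\rangle=\int_\Si(\ze\chi'-\chi\ze'),\qquad h(Z)=\iota^*H'(Z),\qquad B(Z)=\iota^*H''(Z)\iota .
\]
Finally, $\Pi a=a-\na\La\La^*(e\cdot a)$.
\end{notation}
By Lemma~\ref{ext}, $\Pi$ is bounded on $H^1$ and on $L^p$ for $1<p<\infty$. If \eqref{kin} holds, then $b=J^{-1}\Pi^*U$. The operator $\cS$ is antisymmetric. It is compact from $E$ to $Y$, because the embeddings $H^1(\Si)\subset L^8(\Si)$ and $H^{0.5}(\Si)\subset L^3(\Si)$ are compact.

Define $\phi$ by $\phi_t=-\pi-\La\La^*(e\cdot(\om\times b))$ and $\phi(0)=0$. Put $w=(\eta-\eta_0,\phi)$ and $\be=\al-\na\phi$. Then \eqref{mom}, \eqref{kin}, and \eqref{dyn} are equivalent to
\begin{equation}\label{ham}
\cS w_t=h(Z),\qquad\be_t=-\Pi(\curl\be\times b),\qquad Z=(\eta_0,\be)+\iota w .
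\end{equation}
The energy is conserved, since $\frac d{dt}H(Z)=\langle\cS w_t,w_t\rangle-\int_\Om Jb\cdot(\om\times b)=0$.

\begin{lemma}\label{hess}
There is $\ep_1>0$ such that the following statements hold uniformly for $Z,Z'\in\cU$ and $0<\ep\le\ep_1$.

\noindent{\rm(i)} The map $h\colon\cU\to Y$ is smooth, with bounded derivatives. For $j\ge2$,
\[
|H^{(j)}(Z)[Z_1,\dots,Z_j]|\le C_j\nm{Z_1}_{\bE}\nm{Z_2}_{\bE}\nm{Z_3}_{\bX}\cdots\nm{Z_j}_{\bX}.
\]
{\rm(ii)} We have $H''(Z)[\iota w+a,\iota w+a]\ge C^{-1}\nm w_E^2-C\nm{\cS w}_*^2-C\nm a_0^2$.

\noindent{\rm(iii)} The operator $\cS-\ep B(Z)$ is an isomorphism from $E$ to $E^*$ and from $X$ to $Y$. Moreover,
\begin{alignat}{2}
\ep\nm w_E+\nm{\cS w}_*&\le C\nm f_*&\quad&\text{if }(\cS-\ep B)w=f,\label{res1}\\
\nm w_E&\le C\nm{w'}_E&&\text{if }(\cS-\ep B)w=\cS w'.\label{res2}
\end{alignat}
{\rm(iv)} We have $\nm w_X\le C\nm{B(Z)w}_Y+C\nm{\cS w}_Y$. If $Z-Z'=\iota w+a$, then
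\[
\nm w_X\le C\big(\nm{h(Z)-h(Z')}_Y+\nm{\cS w}_Y+\nm a_{L^8}\big).
\]
\end{lemma}
\begin{proof}
(i) The matrix $A$ is a smooth function of $(x,\La\eta,\na\La\eta)$. Hence $\pa_\eta K[\ze]=\int G\cdot(\La\ze,\na\La\ze)$ with $G\in L^4$ quadratic in $\al$. Smoothness of $h$ follows from Lemma~\ref{ext}(ii) and the algebra property of $W^{3/4,4}(\Si)$. In the derivatives of $K$, we place $(\La\ze_i,\na\La\ze_i)$ in $L^{8/3}$ for $i=1,2$ and in $L^\infty$ for $i\ge3$. The bounds then follow from H\"older's inequality, since $3/8+1/8=1/2$. The derivatives of $P$ are estimated directly.

(ii) The same estimates bound the left-hand side from below by
\[
C^{-1}\big(\nm{\na\ze}_{0,\Si}^2+\nm{\na\chi}_0^2\big)-C\big(\nm{\La\ze}_{W^{1,8/3}}^2+\nm\ze_{0,\Si}^2+\nm a_0^2\big).
\]
The embedding $H^{1.5}\subset W^{1,8/3}$ is compact, and $\cS w$ determines $\ze$ and $\chi|_\Si$. Therefore, for every $\ep'>0$,
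\begin{equation}\label{ehr}
\nm{\La\ze}_{W^{1,8/3}}+\nm\ze_{0,\Si}+\nm\chi_{0,\Si}\le\ep'\nm w_E+C_{\ep'}\nm{\cS w}_* .
\end{equation}
Poincar\'e's inequality completes the proof of (ii).

(iii), (iv) If $(\cS-\ep B)w=f$, then $\ep\langle Bw,w\rangle=-\langle f,w\rangle$ and $\nm{\cS w}_*\le\nm f_*+C\ep\nm w_E$. With (ii), this gives \eqref{res1} for small $\ep$. The adjoint obeys the same bound, so the operator is invertible on $E$. If $f=\cS w'$, pairing with $w-w'$ gives $\langle Bw,w\rangle=\langle Bw,w'\rangle$. Then \eqref{res2} follows from (ii) and \eqref{res1}.

Now regard $B(Z_0)$ as a map from $X$ to $Y$. The terms in which $K''$ acts on $\ze$ are bounded by $\nm\ze_{C^1}$, so they are compact. The lower-order terms of $P''$ are compact as well. Thus $B(Z_0)$ is a compact perturbation of a triangular operator whose diagonal entries are the isomorphisms of Lemma~\ref{surf}(i) and Proposition~\ref{divcurl}(i). Hence $\cS-\ep_1B(Z_0)$ has index zero, and it is invertible because it is injective. After shrinking $\cU$, the same is true, with a uniform bound, when $B(Z_0)$ is replaced by $B(Z)$ or by its average over a segment in $\cU$. This gives (iv). Invertibility on $X$ for the other values of $\ep$ follows again from injectivity and the compactness of $\cS$.
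\end{proof}

\section{Regularity estimate for the surface and the velocity}\label{S6}
The first equation in \eqref{ham} and its time derivative have, at a fixed time, the form
\begin{equation}\label{jet}
\cS w_1=h(Z),\qquad\cS w_2=h'(Z)[\iota w_1+\be_1].
\end{equation}
We write $w_j=(\eta_j,\phi_j)$ and $\al_1=\na\phi_1+\be_1$, and we define $b$ and $q$ with $\eta_1$ in place of $\eta_t$.

\begin{proposition}\label{reg}
Let $Z\in\cU$, $\om\in V^2$, $w_1\in X$, $w_2\in E$, and $\be_1\in H^1\cap L^8$ satisfy \eqref{jet}. Then
\[
\nm\eta_{3.5,\Si}+\nm{\eta_1}_{2.5,\Si}+\nm\al_{V^3}+\nm{\al_1}_1
\]
is bounded in terms of the norms in the hypothesis. If in addition $\curl\be_1$ is bounded in $H^{0.5}$, then $\al_1$ is bounded in $H^{1.5}$.
\end{proposition}
\begin{proof}
The second components of \eqref{jet} are \eqref{kin} and its time derivative. Thus $\al$ solves \eqref{dc} with $f=(\La\eta_1)e$ and $f_0=-\pa_s\La\eta_1$. Similarly, $\al_1$ solves it with
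\[
f=(\La\eta_2)e-A_1\al,\qquad f_0=-\pa_s\La\eta_2,\qquad A_1=A'(\eta)[\eta_1]\in W^{1,4}.
\]
Proposition~\ref{divcurl}(ii) gives first $\al\in H^1$ and then $\al_1\in H^1$. Hence $\phi_1\in H^2$, and $\om\times b\in H^1$ by \eqref{mult}. By \eqref{varK},
\[
P'(\eta)=-q-\phi_1-\La^*\big(e\cdot(\om\times b)\big),
\]
and the last two terms belong to $H^{1.5}(\Si)$.

We now alternate Lemma~\ref{surf}(ii) and Proposition~\ref{divcurl}(ii). Since $\al\in H^1\cap L^8$, we have $q\in W^{1,8/5}(\Om)$, whose trace lies in $H^{1/8}(\Si)$. Thus $\eta\in H^{17/8}(\Si)$, and $A,\al,q\in H^{13/8}(\Om)$. This gives $\eta\in H^3(\Si)$, then $A,\al,q\in H^2(\Om)$, and finally $\eta\in H^{3.5}(\Si)$.

Both sides of \eqref{varK0} are smooth functions on an open subset of $W^{7/4,4}\times(H^1\cap L^8)$. Differentiate in the direction $Z_1=(\eta_1,\al_1)$, and then use \eqref{kin} and its time derivative. We obtain
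\begin{equation}\label{varK1}
(\pa_\eta K)'[Z_1]=q_1+\La^*G_1 ,
\end{equation}
where $q_1$ and $G_1$ are the formal time derivatives of $q$ and $J^{-1}e\cdot(\om\times U)$. Each term of $q_1$ is the product of an $H^2$ function and an $H^1$ function. Each term of $G_1$ is the product of a bounded function and an $L^2$ function. Hence \eqref{varK1} belongs to $H^{0.5}(\Si)$. So does $P''(\eta)\eta_1=-\phi_2-(\pa_\eta K)'[Z_1]$, and Lemma~\ref{surf}(iii) gives $\eta_1\in H^{2.5}$.

Now $A,\La\eta_1\in H^3$ and $A_1\in H^2$. The remaining bounds follow from Proposition~\ref{divcurl}(ii) and~(iii).
\end{proof}

\section{The data at $t=0$}\label{S7}
For $Z\in\cU$ with $\om\in V^2$, let $\be_1(Z)=-\Pi(\om\times J^{-1}\Pi^*U)\in L^8$.

\begin{lemma}\label{data}
A state $Z\in\cU$ with $\om\in V^2$ is admissible if and only if \eqref{jet} holds with $\be_1=\be_1(Z)$ for some $w_1\in X$ and $w_2\in E$.
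\end{lemma}
\begin{proof}
Let $Z$ be admissible, and put $\phi_1=-\pi_0-\La\La^*(e\cdot(\om\times b))$. Then $\al_1=\na\phi_1+\be_1$. The first equation in \eqref{jet} follows from \eqref{varP} and \eqref{varK}. The second component of the second equation is condition (b). By Proposition~\ref{divcurl}, it implies $\phi_1\in W^{1,8}$ and $\al_1\in H^1$. Thus \eqref{varK1} holds and defines an element of $H^{0.5}(\Si)$. Differentiating \eqref{varP}, we see that $P''(\eta)\eta_1\in H^{0.5}(\Si)$ as well, because the term on $\ga$ vanishes by (a). We take for $-\phi_2$ an $H^1$ extension of the sum of these two functions.

Conversely, \eqref{jet} gives $\al\in H^1$ as in the preceding proof, and hence $\be_1\in H^1$. Proposition~\ref{reg} then gives the required regularity. The conditions on the contact angle follow from \eqref{varP} and its derivative.
\end{proof}

\begin{proposition}\label{dense}
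Let $Z_0$ be a smooth state with contact angle $\theta$ whose velocity is divergence-free and tangent to the wall. Then there are admissible data $Z_0+\iota w$ with $\nm w_X$ arbitrarily small.
\end{proposition}
\begin{proof}
By \eqref{varP} and \eqref{varK}, we have $h(Z_0)=\cS w_*$ for some $w_*\in E$. For small $w\in X$ and $Z=Z_0+\iota w$, define $w_1\in X$ by
\[
(\cS-\ep B(Z))w_1=\cS(w_*+w/\ep_1)+\ep h'(Z)[\be_1(Z)].
\]
The second equation in \eqref{jet} then holds with $\ep w_2=w_1-w_*-w/\ep_1$. The first is equivalent to
\[
h(Z_0+\iota w)-h(Z_0)-\cS w/\ep_1=\cS(\ep w_2).
\]
By Lemma~\ref{hess}(iii), the left-hand side is a diffeomorphism between neighborhoods of zero in $X$ and $Y$. By the same lemma, $w_1$ and $\ep w_2$ are bounded in $E$, and so $\nm{\cS(\ep w_2)}_*\le C\ep$. Since $\cS\colon E\to Y$ is compact, the right-hand side is a compact continuous function of $w$ that tends to zero in $Y$, uniformly, as $\ep\to0$. Schauder's theorem gives solutions $w$ that tend to zero, and Lemma~\ref{data} applies.
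\end{proof}

\section{Energy estimate on the twice differentiated system}\label{S8}
We now fix admissible data, with $w_1$, $w_2$, and $\be_1$ as in Lemma~\ref{data}. In this section we solve the first equation in \eqref{ham} for a given field $\be$.

\begin{proposition}\label{forced}
For every $M$ there are $T_M\in(0,1]$ and $C_M$ with the following property. Let $T\le T_M$, $\be(0)=\al_0$, $\be_t(0)=\be_1$, and
\[
\sup_{[0,T]}\big(\nm{\be_t}_{L^8}+\nm{\be_{tt}}_0\big)+\int_0^T\nm{\be_{ttt}}_0^2\le M .
\]
Then the problem $\cS w_t=h(Z)$, $w(0)=0$, has a unique solution with $Z=(\eta_0,\be)+\iota w\in\cU$ and
\[
\nm{w_t}_{L^\infty X}+\nm{w_{tt}}_{L^\infty E}\le C_M .
\]
It satisfies $w_t(0)=w_1$. For two such fields, $\sup\nm{w-w'}_E\le C_M\sup\nm{\be_t-\be'_t}_0$.
\end{proposition}
\begin{proof}
Constants may depend on $M$ and on the data, but not on $\ep$.

\emph{The regularized equation.} We first replace $\be$ by fields that are smooth in $t$ with values in $L^8$, satisfy the hypotheses with a larger $M$, and converge to $\be$ in $C([0,T];L^8)$ as $\ep\to0$. To obtain them, mollify $\be-\al_0-t\be_1$ in space, and then approximate its third time derivative while keeping the initial values. Writing $h=h(Z(t))$, we solve
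\begin{equation}\label{regeq}
\cS w_t=h+\ep h_t,\qquad w(0)=0 .
\end{equation}
Since $h_t=Bw_t+h'(Z)[\be_t]$, Lemma~\ref{hess}(iii) shows that this is an ordinary differential equation in $X$. Its solution is smooth in time.

\emph{Bounds at $t=0$.} By \eqref{jet}, we have $(\cS-\ep B)(w_t(0)-w_1)=\ep\cS w_2$. Hence
\[
w_t(0)=w_1+\ep v,\qquad h_t(0)=\cS v,
\]
where $\nm v_E\le C$ by \eqref{res2}. Lemma~\ref{hess}(iv) gives $\nm{w_t(0)}_X\le C$. Put $G=H'''(Z)[Z_t,Z_t,\cdot\,]$, so that $h_{tt}=\iota^*(H''(Z)Z_{tt}+G)$. The derivative of \eqref{regeq} at $t=0$ reads
\[
(\cS-\ep B)w_{tt}(0)=\cS v+\ep\,\iota^*\big(H''(Z_0)\be_{tt}(0)+G(0)\big).
\]
Therefore $\nm{w_{tt}(0)}_E\le C$ by \eqref{res1} and \eqref{res2}.

\emph{The energy estimate.} Let $\cN(t)=1+\sup_{[0,t]}\nm{w_{tt}}_E$, and let $\ccP$ denote polynomials in $\cN(t)$. Solving $h_t+\ep h_{tt}=\cS w_{tt}$ for $h_t$ gives
\[
h_t(t)=e^{-t/\ep}\cS v+\frac1\ep\int_0^te^{-(t-t')/\ep}\cS w_{tt}(t')\,dt' .
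\]
Thus $\nm{h_t}_Y\le C\cN$, and $\nm{w_t}_X\le C\cN$ by Lemma~\ref{hess}(iv). By Lemma~\ref{hess}(i), we have $\nm{G_t}_{\bE^*}\le\ccP$ and $h_{ttt}=Bw_{ttt}+f$ with $\nm f_*\le\ccP+C\nm{\be_{ttt}}_0$. Differentiating \eqref{regeq} twice, we find
\begin{equation}\label{third}
(\cS-\ep B)w_{ttt}=h_{tt}+\ep f .
\end{equation}
Hence $\nm{\cS w_{ttt}}_*\le\ccP+C\nm{\be_{ttt}}_0$ by \eqref{res1}. Pairing \eqref{third} with $w_{ttt}$ and using Lemma~\ref{hess}(ii) gives
\[
\langle h_{tt},w_{ttt}\rangle=-\ep\langle Bw_{ttt}+f,w_{ttt}\rangle\le C\ep\big(\nm{\cS w_{ttt}}_*^2+\nm f_*^2\big).
\]
The energy $\mathcal I=\frac12H''(Z)[Z_{tt},Z_{tt}]+G[Z_{tt}]$ therefore satisfies
\begin{align*}
\mathcal I'&=\langle h_{tt},w_{ttt}\rangle+\big(H''(Z)Z_{tt}+G\big)[\be_{ttt}]+\tfrac12H'''(Z)[Z_t,Z_{tt},Z_{tt}]+G_t[Z_{tt}]\\
&\le\ccP+C\nm{\be_{ttt}}_0^2 .
\end{align*}
Integrating in time, we bound $\mathcal I$, $\nm G_{\bE^*}$, and $\nm{\cS w_{tt}}_*$ by $C+t\ccP$. Lemma~\ref{hess}(ii) then yields $\cN^2\le C+t\ccP$. By continuity, $\cN$ and $\nm{w_t}_X$ remain bounded, and $Z$ remains in a smaller concentric ball, for a time $T_M$ independent of $\ep$.

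\emph{The limit.} Since $\cS$ is compact, $\cS w_t$ and $\cS w$ converge in $C([0,T];Y)$ along a subsequence. So does $h=\cS w_t-\ep h_t$. By Lemma~\ref{hess}(iv), $w$ converges in $C([0,T];X)$, and the limit has the stated properties.

\emph{Dependence on $\be$.} For two solutions write $\dot w=w-w'$, and similarly $\dot Z$ and $\dot\be$. Let $\bar H$ be the average of $H''$ over the segment from $Z'$ to $Z$. Then $\cS\dot w_t=\iota^*\bar H\dot Z$, and pairing with $\dot w_t$ gives
\[
\frac d{dt}\bar H[\dot Z,\dot Z]=\bar H_t[\dot Z,\dot Z]+2\bar H[\dot Z,\dot\be_t].
\]
The form $\bar H_t$ is bounded on $\bE$, and $\nm{\cS\dot w_t}_*\le C\nm{\dot Z}_{\bE}$. Lemma~\ref{hess}(ii) and Gronwall's inequality give the last claim, and with it uniqueness.
\end{proof}

\section{Energy estimate for the difference of two solutions}\label{S9}
The last argument does not suffice for the full system, because the difference of the fields $\be_t$ is not controlled in $L^2$ by $\nm{Z-Z'}_{\bE}$. We avoid this loss by differentiating along the flow and correcting the energy.

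\begin{proposition}\label{diff}
Regular solutions $Z,Z'\colon[0,T]\to\cU$ satisfy \eqref{stab}.
\end{proposition}
\begin{proof}
A dot again denotes a difference, $\bar H$ is as above, and $\ze=\dot\eta$. Write
\[
\cL a=b\cdot\na a+(\na b)^Ta=\curl a\times b+\na(b\cdot a),\qquad f=-\om'\times\dot b .
\]
Define $a$ and $\phi$ by
\[
a_t+\cL a=f,\quad a(0)=\dot\al(0),\qquad\phi_t=b\cdot a-\dot\pi,\quad\phi(0)=0 .
\]
By \eqref{mult}, we have $a\in L^\infty H^1$. The fields $\curl a$ and $\dot\om$ solve the same transport equation, so they are equal. Then \eqref{mom} gives $\dot\al=\na\phi+a$, and in particular $\phi\in L^\infty H^2$.

Put $w=(\ze,\phi)$ and $\cN=\nm w_E+\nm a_0$. Since $b=J^{-1}\Pi^*U$, we have $\nm f_0\le C\cN$, and so $\frac d{dt}\nm a_0^2\le C\cN^2$. As $b$ is tangent to $\pa\Om$, integration by parts gives
\[
\int_\Om(\La\ze')\,e\cdot(\curl a\times b)=\mathcal Q(\ze',a)-\int_\Si\ze'\,b\cdot a,\qquad\mathcal Q(\ze',a)=\int_\Om a\cdot\curl\big((\La\ze')\,b\times e\big).
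\]
The differences of \eqref{kin} and \eqref{dyn} therefore read
\begin{equation}\label{diffeq}
\langle\cS w_t,w'\rangle=\bar H[\dot Z,\iota w']-\mathcal Q(\ze',a)+\int_\Om(\La\ze')\,e\cdot f
\end{equation}
for every test pair $w'=(\ze',\chi')\in E$. In particular $\nm{\cS w_t}_*\le C\cN$. Thus $\ze_t$ is $O(\cN)$ in $H^{0.5}(\Si)^*$, and $\nm{\La\ze_t}_0\le C\cN$ by Lemma~\ref{ext}(ii).

We take $w'=(\pa_t+b\cdot\na)w$, for which $\iota w'=\dot Z_t+(b\cdot\na\ze,\cL\dot\al)-f$. The last term of \eqref{diffeq} is then $O(\cN^2)$. We treat the other three in turn.

Since $b$ is tangent to $\Si$ and $\ga$, the left-hand side equals
\[
\int_\Si(\ze_t\,b\cdot\na\phi-\phi_t\,b\cdot\na\ze)=-\frac d{dt}\int_\Si\phi\,b\cdot\na\ze+\int_\Si\phi\,b_t\cdot\na\ze-\int_\Si\ze_t\,\phi\dive_\Si b .
\]
The second term on the right is $O(\cN^2)$ because $H^1$ functions have traces in $L^4(\Si)$. So is the third, by \eqref{mult}, because $\dive_\Si b$ is the trace of a function in $V^2$.

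The form $\bar H$ is the sum of an integral over $\Om$ of a symmetric quadratic form in $(\La\ze,\na\La\ze,\dot\al)$ and an integral over $\Si$ of one in $(\ze,\na\ze)$. By \eqref{class}, their coefficients are Lipschitz in space. By Lemma~\ref{ext}(iii), replacing $\dot Z$ by $(b\cdot\na\ze,\cL\dot\al)$ amounts to applying $b\cdot\na$ to these variables, up to errors that are $O(\cN)$ in $L^2$. One integration by parts gives
\[
\bar H[\dot Z,\iota w']=\frac12\frac d{dt}\bar H[\dot Z,\dot Z]+O(\cN^2).
\]

In the same way, $\mathcal Q(b\cdot\na\ze,a)+\mathcal Q(\ze,\cL a)=O(\cN^2)$. The only unbounded coefficient that appears here is $b\cdot\na\curl(b\times e)$. It belongs to $H^1\subset L^6$ by \eqref{con}, and it multiplies $a\,\La\ze$. The term in which $\pa_t$ falls on the coefficient of $\mathcal Q$ is also $O(\cN^2)$, since $b_t$ and $\La\ze$ belong to $H^{1.5}\subset W^{1,3}$. Using $a_t=f-\cL a$, we obtain
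\[
\mathcal Q(\ze_t+b\cdot\na\ze,a)=\frac d{dt}\mathcal Q(\ze,a)+O(\cN^2).
\]

Altogether, for any constant $C_1$, the quantity
\[
\mathcal I=\frac12\bar H[\dot Z,\dot Z]-\mathcal Q(\ze,a)+\int_\Si\phi\,b\cdot\na\ze+C_1\big(\nm{\cS w}_*^2+\nm a_0^2\big)
\]
satisfies $\mathcal I'\le C\cN^2$. By Lemma~\ref{hess}(ii) and \eqref{ehr}, it is comparable to $\cN^2$ when $C_1$ is large. Gronwall's inequality concludes the proof.
\end{proof}

\section{Proof of the existence theorem}\label{S10}
\begin{proof}[Proof of Theorem~\ref{T1}]
Let $\cK$ be the set of fields $\be$ with $\be(0)=\al_0$ and $\be_t(0)=\be_1$ such that, on $[0,T]$,
\[
\nm{\curl\be}_{V^2}\le R_1,\qquad\nm{\be_t}_{L^8}+\nm{\be_{tt}(0)}_0\le R_2,\qquad\nm{\be_{tt}}_1+\nm{\be_{ttt}}_0\le R_3 .
\]
This set is convex and compact in $C^2([0,T];L^2)$. We shall choose $R_1,R_2,R_3\ge1$ and $T$ in this order, with $TR_3^2\le1$.

For $\be\in\cK$, Proposition~\ref{forced} applies with $M$ depending only on $R_2$. Also, $\nm{\be_t}_1\le\nm{\be_1}_1+1$. Hence Proposition~\ref{reg} applies at almost every time. Together with $b=J^{-1}(U-(\La\eta_t)e)=J^{-1}\Pi^*U$, it gives
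\begin{equation}\label{bb}
\nm b_{V^3}+\nm{b_t}_1+\nm{b_{tt}}_0\le C(R_1,R_2).
\end{equation}
For the last term we used that $A_{tt},J_{tt}\in L^3$ and $\al_{tt}\in L^2$. Let $\bar\om$ be the solution given by Lemma~\ref{transport} with data $\curl\al_0$, and define
\[
\bar\be(t)=\al_0-\int_0^t\Pi(\bar\om\times b).
\]
Then $\curl\bar\be=\bar\om$ and $\bar\be_t(0)=\be_1$.

For small $T$, Lemma~\ref{transport} bounds $\nm{\bar\om}_{V^2}$ in terms of the data. This fixes $R_1$. Next, $\nm{\bar\be_t}_{L^8}\le CR_1$ because $Z\in\cU$, and $\bar\be_{tt}(0)$ depends only on the data because $Z_t(0)=\iota w_1+\be_1$. This fixes $R_2$. Finally, \eqref{bb}, \eqref{mult}, and Lemma~\ref{transport} bound $\bar\om_t$ and $(\bar\om\times b)_t$ in $H^1$. They therefore bound $\bar\om_{tt}=-\curl(\bar\om\times b)_t$ in $L^2$, and also
\[
(\bar\om\times b)_{tt}=\bar\om_{tt}\times b+2\bar\om_t\times b_t+\bar\om\times b_{tt}.
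\]
These bounds depend only on $R_1$ and $R_2$, which fixes $R_3$. Thus $\be\mapsto\bar\be$ maps $\cK$ to itself when $T$ is small. The same construction with $b(t)\equiv b(0)$ shows that $\cK$ is not empty, if the constants are chosen large enough.

Suppose that $\be^n\to\be$ in $\cK$. Proposition~\ref{forced} gives $b^n\to b$ in $L^\infty L^2$, and by \eqref{bb} also in $L^\infty H^1$. The $L^2$ estimate for the transport equation yields $\bar\om^n\to\bar\om$ and $\bar\be^n\to\bar\be$ in $L^\infty L^2$. By compactness, $\bar\be^n\to\bar\be$ in $\cK$. Schauder's theorem now provides a fixed point, which solves \eqref{ham}. At the fixed point $\curl\be_t=\om_t\in H^1$, so Proposition~\ref{reg} bounds the norms \eqref{class}. We have obtained a regular solution.

The estimate \eqref{stab} is Proposition~\ref{diff}. Regular solutions are continuous in $\bX$. If two of them agree at some time, we use the same coordinates for both, as Remark~\ref{chart} allows, and center $\cU$ at their common value. Then \eqref{stab} shows that they agree slightly longer. This proves uniqueness.
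\end{proof}

\section{Formation of singularities}\label{S11}
\begin{proof}[Proof of Theorem~\ref{T2}]
By uniqueness, a regular solution with axisymmetric data is axisymmetric. As long as the contact line is on the vertical wall, the left-hand side of \eqref{deep} is conserved. All its terms except the third are nonnegative, so the height of the contact line stays above $-d$.

The gradient of $u$ is continuous up to the boundary, in space and time. The flow preserves the wall, the free surface, and the contact line. Let $\Xi=\curl u$ and $D_t=\pa_t+u\cdot\na$. The azimuthal momentum equation and the vorticity equation give, along every trajectory,
\begin{equation}\label{axi}
D_t(ru_\vt)=0,\qquad D_t\Xi_r=\Xi_r\pa_ru_r+\Xi_3\pa_3u_r,\qquad D_t\Xi_\vt=\frac{u_r\Xi_\vt-2u_\vt\Xi_r}r .
\end{equation}
Here $\Xi_r=-\pa_3u_\vt$ and $\Xi_\vt=\pa_3u_r-\pa_ru_3$. In integrated form, these identities extend to boundary trajectories by continuity.

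From now on all quantities are evaluated on $\ga(t)$. Since $u_r=0$ on the wall, we have $u_r=\pa_3u_r=0$. Put $\la=\pa_ru_r$. By incompressibility, the gradient of $(u_r,u_3)$ with respect to $(r,x_3)$ is
\[
M=\begin{pmatrix}\la&0\\ -\Xi_\vt&-\la\end{pmatrix}.
\]
The meridian section of $\Ga(t)$ is transported by $(u_r,u_3)$. Hence a material tangent vector $\xi$ to it at the contact point satisfies $\xi'=M\xi$. By Young's law, $\xi$ remains parallel to $(\sin\theta,\cos\theta)$. This vector is therefore an eigenvector of $M$, and its first component shows that the eigenvalue is $\la$. The second component gives
\begin{equation}\label{key}
\Xi_\vt=-2\la\cot\theta .
\end{equation}
By \eqref{axi}, $u_\vt$ is constant, $\Xi_r'=\la\Xi_r$, and $\Xi_\vt'=-2u_\vt\Xi_r/R$. Put $m=2R^{-1}u_\vt\Xi_r\tan\theta$, so that $m(0)=\mu$. Then \eqref{key} gives $\la(0)=\la_0$ and the closed system
\[
2\la'=m,\qquad m'=\la m .
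\]
The quantity $m-\la^2$ is conserved, and therefore
\begin{equation}\label{ric}
2\la'=\la^2-\la_0^2+\mu .
\end{equation}

Under the assumptions of (i), the right-hand side of \eqref{ric} is positive on $[\la_0,\infty)$. Its solution tends to infinity at $T_*$, with $(T_*-t)\la\to2$ and $(T_*-t)^2m\to4$. Thus no regular solution exists on $[0,T_*]$. Next, $\xi\cdot\na(ru_\vt)$ is constant and $\xi'=\la\xi$. Since the derivative of $ru_\vt$ along the unit tangent is $\pm R\,\Xi\cdot n$, where $n$ is the normal to $\Ga(t)$, we have
\begin{equation}\label{normal}
(\Xi\cdot n)'=-\la\,\Xi\cdot n .
\end{equation}
In case (i), it follows that $\Xi\cdot n$ stays bounded, while $\Xi_\vt=O((T_*-t)^{-1})$ and $\Xi_r$ is a nonzero multiple of $m$. These three components determine $\Xi$, which proves (i).

Under the assumptions of (ii), the solution of \eqref{ric} is global and tends to $-\sqrt{\la_0^2-\mu}<0$. If the flow remains regular, then $\Xi\cdot n$ grows exponentially by \eqref{normal}.
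\end{proof}

\begin{remark}
The derivation of \eqref{ric} uses only that the flow is axisymmetric and that the velocity and the surface are $C^1$ near the contact line. The breakdown is thus not an artifact of the class \eqref{class}. Neither $\si$ nor $g$ appears in \eqref{ric}.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{C1}]
At rest, the surface is the classical meniscus \cite[Chapter~2]{Fi}. It is a smooth radial graph $x_3=\Phi(r)$ of mean zero, independent of $d$, with $\Phi(0)<\Phi(R)$ and $\Phi'(R)=\cot\theta$. The linearized capillary problem is coercive on functions of mean zero. By the implicit function theorem, for small $\varpi$ there is a surface with the same properties, at distance $O(\varpi^2)$ and again denoted by $\Phi$, on which
\[
p_\varpi=\tfrac12\varpi^2r^2-gx_3+\text{const}
\]
equals $\si\kappa$. Together with $u=\varpi re_\vt$, this is the steady rigid rotation. We keep this surface and change only the velocity.

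Let $z_0=\Phi(R)$ and fix $z_1\in(\Phi(0),z_0)$. Choose a smooth function $f$ with $f=0$ on $(-\infty,z_1]$ and $f'=1$ near $z_0$. Define
\[
\psi=(x_3-\Phi(r))f(x_3),\qquad I=\int_r^R\pa_3^2\psi(r',x_3)\,r'dr',\qquad u_0=\big(\varpi^2r^2+\ep(r\pa_r\psi-I)\big)^{1/2}e_\vt .
\]
In the liquid, $\psi$ and $I$ vanish near the axis and below the height $z_1$. For $\ep\le c\varpi^2$, the field $u_0$ is therefore smooth and within $O(\ep/\varpi)$ of the rigid rotation. It is divergence-free and tangent to the whole boundary. Taking $\Si=\Ga(0)$, we have $\eta_0=\eta_1=0$, so condition (a) of Definition~\ref{D1} holds.

The function $p_0=p_\varpi+\ep\psi$ equals $\si\kappa$ on $\Ga(0)$, and the corresponding acceleration is
\[
-u_0\cdot\na u_0-\na p_0-ge_3=-\ep\big(r^{-1}I\,e_r+\pa_3\psi\,e_3\big).
\]
This field is smooth, divergence-free, and tangent to the wall. Hence condition (b) holds, with $\eta_2$ equal to its normal component on $\Ga(0)$, and the data are admissible. They satisfy \eqref{deep} if $d$ is large and $\varpi$ is then small.

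On the contact line we have $(\curl u_0)_\vt=0$ and
\[
\pa_3(u_{0\vt}^2)=\ep R\,\pa_r\pa_3\psi=-\ep R\cot\theta .
\]
Thus $\la_0=0$ and $\mu=\ep$. Theorem~\ref{T1} provides a regular solution, and by Theorem~\ref{T2} it does not extend to $T_*=\pi/\sqrt\ep$. The last assertion follows by taking $\ep=c\varpi^2$.
\end{proof}

\end{document}
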